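\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Hh}{\mathbb H}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\sT}{\mathsf T}
\newcommand{\sH}{\mathsf H}
\newcommand{\sX}{\mathsf X}
\newcommand{\pp}{\mathsf p}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The zero mode and the correlation length for\\ the Ising model on a cylinder in dimensions 5 and higher}
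\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the critical finite-size scaling of the nearest-neighbour Ising model on the cylinder $\Z\times(\Z/L\Z)^{d-1}$, for every $d\ge5$. We prove that at the critical point of $\Z^d$ the correlation length is of order $L^{(d-1)/3}$, as predicted by Br\'ezin in 1982. Throughout a critical window of width $L^{-2(d-1)/3}$, the rescaled low-lying spectrum of the transfer matrix converges to the spectrum of a quartic oscillator, as predicted by Br\'ezin and Zinn-Justin. The magnetisation of the layers converges to the ground state process of that oscillator. The proof follows Park and Slade in isolating the zero mode and shifting its mass. Random currents take the place of their renormalisation group, and no small parameter is needed.
\end{abstract}

\section{Introduction and main results}

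\subsection{Introduction}

In dimensions $d>4$ the Ising model has mean-field critical exponents, yet its finite-size scaling is not that of a free field. Under periodic boundary conditions a constant field costs no gradient energy, and this \emph{zero mode} is confined only by the quartic interaction. Br\'ezin \cite{Brez82} predicted a consequence for the cylinder $\Z\times(\Z/L\Z)^{d-1}$: at the critical point of $\Z^d$, its correlation length should be of order $L^{(d-1)/3}$, far larger than its circumference. Br\'ezin and Zinn-Justin \cite{BZ85} went on to predict that the transfer matrix reduces to the Hamiltonian of a single anharmonic oscillator. The physics literature on correlation lengths that exceed the system size is reviewed in \cite{BEHK22}.

Mathematical work has dealt with boxes and tori, where the zero mode is a single variable. For the weakly-coupled hierarchical $|\varphi|^4$ model, Michta, Park and Slade \cite{MPS} found its limit law, and Park and Slade \cite{PS} showed that it creates a plateau in the two-point function. The weakly-coupled Euclidean model on the torus is treated in \cite{Park}. For the Ising model, Liu, Panis and Slade \cite{LPS} established the torus plateau at the high-temperature edge of the critical window, and free boundary conditions are studied in \cite{CJN}. See \cite{LPS-survey} for a survey. On a cylinder the zero mode is a random function, and to our knowledge even Br\'ezin's exponent has remained unproved.

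We prove both predictions for the nearest-neighbour model. For every $d\ge5$:
\begin{itemize}
\item At $\beta_c$, the correlation length is of order $L^{(d-1)/3}$ and the susceptibility is of order $L^{2(d-1)/3}$.
\item In a window of width $L^{-2(d-1)/3}$, on both sides of $\beta_c$, the low-lying levels of the transfer matrix converge, with multiplicity, to those of a quartic oscillator. Their ratios do not depend on $d$ in the limit.
\item The layer magnetisation has a non-Gaussian scaling limit. The plateau of the two-point function is modulated along the cylinder by a universal profile.
\end{itemize}

Our guiding idea comes from \cite{MPS,PS}. There, the non-constant modes are integrated out first, with observables inserted and followed across scales. What remains is an integral over the zero mode, on which a change of temperature or boundary condition acts as a shift of the mass. We apply this to the zero mode of each layer. In the absence of a renormalisation group for the Ising model, we insert the energy as an observable and prove that, at long distances, it acts as a multiple of the square of the zero mode. A change of $\beta$ is therefore asymptotically an exact shift of the mass. This lets us reach the whole window from very large mass, where the first four cumulants suffice.

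Several tools have earlier sources. The second moment argument in Lemma~\ref{lem:currents} adapts the mixing argument of Aizenman and Duminil-Copin \cite{ADC}, which Panis \cite{Panis} used to find the amplitude of the susceptibility on $\Z^d$. Folded currents come from \cite{ADTW} and were also used in \cite{DP}. The coupling in Appendix~\ref{app} is that of \cite{LPS}. The auxiliary Gaussian field in Section~\ref{sec:ident} is a Hubbard--Stratonovich field, used much as in \cite{BD}.

\medskip\noindent
Notation: $a\sim b$ means $a/b\to1$, and $a\asymp b$ means that $a/b$ is bounded above and below by positive constants. We write $|x|$ for the $\ell^\infty$ distance from the origin, also on a torus, and $|x|_+=\max\{|x|,1\}$.

\subsection{The model}

\subsubsection{The cylinder and its transfer matrix}

On a finite graph, $\la\cdot\ra$ denotes expectation for spins $\sigma_x=\pm1$ with weight $\exp(\beta\sum_{xy}\sigma_x\sigma_y)$, where the sum is over edges. On an infinite graph we take the limit with free boundary conditions. We write $\la F;F'\ra$ for the covariance, $G(x,y)=\la\sigma_x\sigma_y\ra$, $G(x)=G(0,x)$ and $\chi=\sum_xG(x)$. For $\Z^d$ we write $G^\Z_\beta$ and $\chi^\Z(\beta)$, the critical point is $\beta_c$, and $G_c=G^\Z_{\beta_c}$.

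Let $d\ge5$ and let $L\ge4$ be even. The cylinder $\Z\times(\Z/L\Z)^{d-1}$ consists of \emph{layers} $\{x_1=j\}$ with $A=L^{d-1}$ sites each. Its susceptibility is $\chi_L(\beta)$, and the magnetisation of layer $j$ is $M_j=\sum_{x:x_1=j}\sigma_x$. For configurations $\eta,\eta'$ on a layer, let
\[
E(\eta,\eta')=\sum_x\eta_x\eta'_x+\frac12\sum_{xy}(\eta_x\eta_y+\eta'_x\eta'_y).
\]
The \emph{transfer matrix} $\sT$ is the positive definite matrix $e^{\beta E(\eta,\eta')}$ divided by its largest eigenvalue. We denote its eigenvalues by $e^{-m_j}$, with $0=m_0<m_1\le m_2\le\cdots$. The \emph{correlation length} is $\xi_L(\beta)=1/m_1$.

\subsubsection{The quartic oscillator}

For $s\in\R$, let
\[
\sH_s=-\frac12\frac{d^2}{dy^2}-\frac s2y^2+\frac14y^4\qquad\text{on }L^2(\R).
\]
Let $0<\mathsf m_1(s)<\mathsf m_2(s)<\cdots$ be the distances from its lowest eigenvalue to the higher ones. Let $\sX_s$ be its \emph{ground state process}, the stationary diffusion with generator $\frac12\partial_y^2+(\log\Omega_s)'\partial_y$, where $\Omega_s>0$ is the ground state. The \emph{universal profile} is
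\[
f(s)=\int_\R\E[\sX_s(0)\sX_s(t)]\,dt .
\]

\subsection{Main results}

All limits $L\to\infty$ are through even integers.

\begin{theorem}\label{thm:1}
For $d\ge5$,
\[
\xi_L(\beta_c)\asymp L^{(d-1)/3},\qquad \chi_L(\beta_c)\asymp L^{2(d-1)/3}.
\]
\end{theorem}

The limit $z=\lim_{\beta\uparrow\beta_c}[(\beta_c-\beta)\chi^\Z(\beta)]^{-1}$ exists and is positive. This is proved in \cite{Panis}, and it also follows from Corollary~\ref{cor:Zd}. We define a length scale, a window scale and a field scale by
\[
\lambda_L=\mathsf m_1(0)\,\xi_L(\beta_c),\qquad w_L=\frac{f(0)}{z\chi_L(\beta_c)},\qquad h_L=(zw_L\lambda_LA)^{-1/2}.
\]
By Theorem~\ref{thm:1}, $w_L\asymp h_L^2\asymp L^{-2(d-1)/3}$. The next theorem has no further adjustable constants.

\begin{theorem}\label{thm:2}
Let $d\ge5$, $s\in\R$ and $\beta=\beta_c+sw_L$. As $L\to\infty$:
\begin{enumerate}
\item[(i)] $\lambda_Lm_j\to\mathsf m_j(s)$ for every $j\ge1$.
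\item[(ii)] The process $(h_LA)^{-1}M_{\lfloor\lambda_Lt\rfloor}$, $t\in\R$, converges in law to $\sX_s$, locally uniformly. Its moments also converge.
\item[(iii)] $zw_L\chi_L(\beta)\to f(s)$.
\end{enumerate}
\end{theorem}

For example, at $\beta_c$ the ratio $m_2/m_1$ tends to $\mathsf m_2(0)/\mathsf m_1(0)\approx2.33$ in every dimension $d\ge5$. By (ii), the average of $G(x)$ over layer $\lfloor\lambda_Lt\rfloor$ is asymptotic to $h_L^2\,\E[\sX_s(0)\sX_s(t)]$. This is the cylinder's version of the plateau.

The boundary condition matters. With free lateral boundary conditions there is no zero mode, and the proof of Proposition~\ref{prop:apriori}(iii) shows that at $\beta_c$ the two-point function then decays on a scale $O(L)$.

\subsection{Known results that we use}\label{sec:known}

On $\Z^d$ with $d>4$ and $\eps=\beta_c-\beta\ge0$, it is known \cite{Aize82,DP} that
\begin{equation}\label{eq:Zd}
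\chi^\Z(\beta)\asymp\eps^{-1},\qquad G^\Z_\beta(x)\le C|x|_+^{2-d}e^{-c\sqrt\eps|x|}.
\end{equation}
The Gibbs measure at $\beta_c$ is unique \cite{ADS}. Hence correlations on tori converge locally to those of this measure whenever $\beta\to\beta_c$ and all sides tend to infinity.

On any finite graph we have the Griffiths and FKG inequalities, and the Gaussian inequality \cite{New75a}, which bounds a $2n$-point function by the sum over pairings. The joint cumulants $u_{2n}$ of the spins obey $(-1)^{n-1}u_{2n}\ge0$ \cite{Shlo86}. In particular, with $U(a,b;x,y)=\la\sigma_a\sigma_b;\sigma_x\sigma_y\ra$,
\begin{equation}\label{eq:Leb}
0\le U(a,b;x,y)\le G(a,x)G(b,y)+G(a,y)G(b,x).
\end{equation}
If $M$ is a nonnegative linear combination of spins, then by the Lee--Yang theorem its cumulants have the form \cite{New75b}
\begin{equation}\label{eq:LY}
|\kappa_{2n}(M)|=\frac{(2n)!}{n}\sum_j\alpha_j^{-2n},\qquad\alpha_j>0.
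\end{equation}

On a torus with even sides, $G(x)$ is nonincreasing in each $|x_i|$ \cite{MMS}. Also, Gaussian domination \cite{FSS} holds:
\begin{equation}\label{eq:GD}
\la e^{(h,\sigma)}\ra\le\exp\Big(\frac1{2\beta}(h,(-\Delta)^{-1}h)\Big)\qquad\text{if }\sum_xh_x=0.
\end{equation}
Thus $\hat G(k)\le[2\beta\sum_i(1-\cos k_i)]^{-1}$ for $k\ne0$, and the same infrared bound holds on $\Z^d$ for $\beta<\beta_c$. Facts about random currents are recalled in Section~\ref{sec:currents}.

\subsection{Open problems}

\noindent\textbf{Problem 1.} Prove that the ratios implicit in Theorem~\ref{thm:1} converge. We show only that they stay in a compact subset of $(0,\infty)$.

\smallskip\noindent\textbf{Problem 2.} Extend the results to $d=4$, where logarithmic corrections are expected. Extend them also to $\Z^k\times(\Z/L\Z)^{d-k}$ with $k=2,3$, where the limit should be the continuum $\varphi^4_k$ measure.

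\subsection{Guide to paper}

In Section~\ref{sec:red}, we deduce both theorems from three propositions. The main one, Proposition~\ref{prop:energy}, concerns the energy observable and is proved in Section~\ref{sec:energy}. Proposition~\ref{prop:circle} identifies the law of the zero mode and is proved in Section~\ref{sec:zero}. Proposition~\ref{prop:apriori} contains a priori bounds and is proved in Appendix~\ref{app}, independently of the other sections.

\section{Reduction of proof of main results}\label{sec:red}

\subsection{Scaling and a priori bounds}

Until the last step of the proof, we use the parametrisation
\[
\ell=A^{1/3}=L^{(d-1)/3},\qquad\beta=\beta_c+s\ell^{-2}.
\]
Note that $\ell/L\ge L^{1/3}$. We approximate the cylinder by tori $\T_N=(\Z/N\Z)\times(\Z/L\Z)^{d-1}$, where $N$ is even and $N\sim T\ell$ for a fixed $T>0$. The volume is $V=NA\sim T\ell^4$. We write $\la\cdot\ra_N$ when $N$ needs to be shown. For $\beta<\beta_c$ and $x\in\T_N$, let $\Gamma(x)$ be the sum of $G^\Z_\beta(x')$ over the points $x'\in\Z^d$ that project to $x$.

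A sequence $s_L$ is \emph{admissible} if both $s_L$ and $\ell^{-2}\chi_L(\beta_c+s_L\ell^{-2})$ are bounded. Any bounded sequence below an admissible one is admissible. We will eventually show that all bounded sequences are admissible.

\begin{proposition}\label{prop:apriori}
The following hold on $\T_N$ for large $L$.
\begin{enumerate}
\item[(i)] Along an admissible sequence,
\[
G(x)\le C(|x|_+^{2-d}+\ell^{-2}),\qquad\chi\le C\ell^2,\qquad\|G\|_2\le C,\qquad\Tr\sT^N\le C.
\]
\item[(ii)] Let $s=-K^2$ with $K\ge1$. Then $\chi_L\le CK^{-2}\ell^2$, so $s$ is admissible. With constants depending only on $d$ and $T$, we have $\|G\|_2\le C$ and
\begin{gather*}
\sum_{x:x_1=j}G(x)\le CK^{-1}\ell e^{-cK|j|/\ell},\qquad\|G-\Gamma\|_1\le CK^{-5}\ell^2,\\
0\le2\log\Tr\sT^N-\log\Tr\sT^{2N}\le Ce^{-cK}.
\end{gather*}
\item[(iii)] Let $\Hh$ be the subgraph of $\T_N$ in which one coordinate $x_i$, $i\ge2$, is restricted to $L/2-1$ consecutive values. For bounded $s$ and all $v\in\Hh$,
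\[
\sum_wG_\Hh(v,w)e^{c|w_1-v_1|/L}\le CL^2.
\]
\end{enumerate}
\end{proposition}

The rescaled zero mode is the function $X$ on $\R/T\Z$ that linearly interpolates the values $X(jT/N)=\ell^{-2}M_j$. We set $Q=\int X(t)^2dt$. By \eqref{eq:GD}, $X(t)-X(t')$ is sub-Gaussian with variance parameter at most $C|t-t'|$. Along an admissible sequence, $\la X(0)^2\ra\le C$ by (i). Thus the laws of $X$ are tight in $C(\R/T\Z)$, and by the Gaussian inequality their exponential moments are bounded.

\subsection{The energy observable}

Let $E_j$ be the function $E$ evaluated on layers $j$ and $j+1$, and let
\[
O_j=E_j-\frac z{4A}(M_j^2+M_{j+1}^2).
\]
For a function $F$ of the spins, $\partial_s\la F\ra=\la F;\ell^{-2}\sum_jE_j\ra$. By the bound on increments of $X$,
\begin{equation}\label{eq:split}
\ell^{-2}\sum_jE_j=\frac z2Q+\ell^{-2}\sum_jO_j+o(1)\qquad\text{in }L^2.
\end{equation}
For any set $I$ of layers, \eqref{eq:Leb} and Proposition~\ref{prop:apriori}(i) give
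\begin{equation}\label{eq:var}
\operatorname{Var}\Big(\ell^{-2}\sum_{j\in I}O_j\Big)\le C|I|/\ell .
\end{equation}
So the last sum in \eqref{eq:split} has bounded variance. The next proposition says that it has no long-range correlations.

\begin{proposition}\label{prop:energy}
For every $T>0$ and every admissible sequence,
\[
\sum_{N/4\le j\le3N/4}\la O_0;O_j\ra_N=o(\ell^3).
\]
\end{proposition}

It follows that a change of temperature shifts the mass of the zero mode.

\begin{lemma}\label{lem:tilt}
Let $s_L\to s$ and $s'_L\to s'$ be admissible, with $s'_L\le s_L$. If the law of $X$ at $s_L$ converges to $\mu$, then its law at $s_L'$ converges to the probability measure proportional to $e^{-z(s-s')Q/2}\mu$. Moreover, $\la O_0\ra_N-\la O_0\ra_{2N}=o(\ell)$.
\end{lemma}

\begin{proof}
Fix a small $\delta>0$ and let $n=\lceil\delta\ell\rceil$. By Proposition~\ref{prop:energy} on $\T_{2n}$, there is a $j$ with $\la O_0;O_j\ra_{2n}\le o(\ell^2)$. Let $\bar o=\la O_0\ra_{2n}$, and let $\mathsf O$ be the symmetric matrix obtained by multiplying $\sT$ entrywise by $O_0-\bar o$. In an eigenbasis of $\sT$,
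\[
\Tr(\sT^{2n})\,\la O_0;O_j\ra_{2n}=\sum_{a,b}\mathsf O_{ab}^2\,e^{-(j-1)m_a-(2n-j-1)m_b}\ge\|\sT^n\mathsf O\sT^n\|_{\rm HS}^2 .
\]
The trace is bounded, so $\|\sT^n\mathsf O\sT^n\|_{\rm HS}=o(\ell)$.

Now work on $\T_N$ with $N\ge4n+2$. The conditional expectation of $O_0-\bar o$, given layers $-n$ and $n+1$, is the ratio of the entries of $\sT^n\mathsf O\sT^n$ and $\sT^{2n+1}$. By the Cauchy--Schwarz inequality, its $L^1$ norm is at most
\[
\|\sT^n\mathsf O\sT^n\|_{\rm HS}\,\frac{\|\sT^{N-2n-1}\|_{\rm HS}}{\Tr\sT^N}\le\|\sT^n\mathsf O\sT^n\|_{\rm HS}=o(\ell).
\]
This gives $\la O_0\ra_N=\bar o+o(\ell)$, and likewise for $2N$, which proves the last claim. By the Markov property, it also gives $\la F;O_0\ra=o(\ell)\|F\|_\infty$ whenever $F$ does not depend on the layers strictly between $-n$ and $n+1$.

Let $F$ be a bounded Lipschitz function of $X\in L^2(\R/T\Z)$. Replace $X$ by the step function built from $r$ equally spaced layers. By the increment bound and \eqref{eq:var}, this changes $\la F;\ell^{-2}\sum_jO_j\ra$ by $O(r^{-1/2})$. The indices $j$ within distance $n+1$ of these layers contribute $O(\sqrt{r\delta})$, again by \eqref{eq:var}. The other indices contribute $o(1)$. Letting $L\to\infty$, then $\delta\to0$, then $r\to\infty$, we obtain from \eqref{eq:split} that
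\begin{equation}\label{eq:deriv}
\partial_s\la F\ra=\tfrac z2\la F;Q\ra+o(1).
\end{equation}
This holds along every admissible sequence, so it holds uniformly on $[s'_L,s_L]$. It is also uniform over $F$ with given sup and Lipschitz norms.

For $u\in[s_L',s_L]$, let $D_u=e^{-z(u-s'_L)Q/2}$, which is bounded and Lipschitz. By \eqref{eq:deriv}, the $u$-derivative of $\la FD_u\ra/\la D_u\ra$, with expectations taken at $u$, is $o(1)$. Integration over $u$ completes the proof.
\end{proof}

\subsection{Integration over the zero mode}

For $\omega,g>0$, let
\[
\sH(s,\omega,g)=-\frac1{2\omega}\frac{d^2}{dx^2}-\frac{zs}2x^2+\frac g4x^4 .
\]
Let $\mu^T_{s,\omega,g}$ be the law on $C(\R/T\Z)$ associated with $\Tr e^{-T\sH(s,\omega,g)}$ by the Feynman--Kac formula. Its density with respect to the centred Gaussian law of covariance $(z-\omega\partial_t^2)^{-1}$ is proportional to
\[
\exp\Big(\frac{z(s+1)}2Q-\frac g4\int X^4\Big).
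\]
Let $N_0=2\lceil\ell/2\rceil$.

\begin{proposition}\label{prop:circle}
Every sequence of values of $L$ has a subsequence with the following property. There are $\omega>0$ and $g_T>0$, for $T=1,2,4,\ldots$, such that on $\T_{TN_0}$ the law of $X$ at $s=-1$ converges to $\mu^T_{-1,\omega,g_T}$. The pair $(\omega,g_1)$ lies in a compact subset of $(0,\infty)^2$ that depends only on $d$.
\end{proposition}

\subsection{Proof of main results}

\begin{proof}[Proof of Theorems~\ref{thm:1} and \ref{thm:2}]
We work along a subsequence given by Proposition~\ref{prop:circle}. Let $s_L\to s$ be admissible, and let $N=TN_0$ with $T\in\{1,2,4,\ldots\}$. By tightness and Lemma~\ref{lem:tilt}, the law of $X$ at $s_L$ converges to $\mu^T_{s,\omega,g_T}$.

\smallskip\noindent\emph{Step 1: the spectrum.} Let
\begin{align*}
\Phi_L(s)&=2\log\Tr\sT^N-\log\Tr\sT^{2N},\\
\Phi(s)&=2\log\Tr e^{-T\sH(s,\omega,g_T)}-\log\Tr e^{-2T\sH(s,\omega,g_{2T})}.
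\end{align*}
The normalisation of $\sT$ cancels in $\Phi_L$. So, by \eqref{eq:split} and Lemma~\ref{lem:tilt},
\[
\Phi_L'=2N\ell^{-2}(\la E_0\ra_N-\la E_0\ra_{2N})=z\la Q\ra_N-\tfrac z2\la Q\ra_{2N}+o(1)\longrightarrow\Phi' .
\]
Hence $\Phi_L(s_L)-\Phi_L(-K^2)\to\Phi(s)-\Phi(-K^2)$. By Proposition~\ref{prop:apriori}(ii), it follows that $|\Phi(-K^2)-\Phi(-K'^2)|\le Ce^{-cK}$ for $K'>K$.

On the other hand, the spectral gap of $\sH(-K^2,\omega,g)$ is of order $K$, and first-order perturbation of the harmonic oscillator gives
\[
\Phi(-K^2)=(c_0+o(1))(g_{2T}-g_T)K^{-2}+O(e^{-cK}),\qquad c_0>0.
\]
Therefore all $g_T$ equal a common value $g$, $\Phi(-\infty)=0$, and $\Phi_L(s_L)\to\Phi(s)$.

Since $\log\Tr\sT^N$ is nonnegative, nonincreasing in $N$ and bounded in $L$, we can telescope:
\[
\log\Tr\sT^N=\sum_{i\ge0}2^{-i-1}\big(2\log\Tr\sT^{2^iN}-\log\Tr\sT^{2^{i+1}N}\big),
\]
with uniformly small tails. Thus $\Tr\sT^{TN_0}\to\sum_{j\ge0}e^{-Te_j}$, where $0=e_0<e_1<\cdots$ are the eigenvalues of $\sH(s,\omega,g)$ measured from the lowest one.

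The bound $\Tr\sT^{N_0}\le C$ gives $e^{-N_0m_j}\le C/(j+1)$. By dominated convergence, any joint subsequential limits $e_j'\in[0,\infty]$ of $\ell m_j$ satisfy $\sum_je^{-Te_j'}=\sum_je^{-Te_j}$ for $T=2,4,\ldots$. Letting $T\to\infty$ identifies the exponents one at a time. Hence
\begin{equation}\label{eq:spec}
\ell m_j\to e_j\qquad(j\ge1).
\end{equation}

\smallskip\noindent\emph{Step 2: the cylinder.} If $F$ depends on at most $N/2$ consecutive layers, then its expectations on $\T_N$ and on the cylinder differ by at most $2\|F\|_\infty(\Tr\sT^{N/2}-1)$. By Step 1, this tends to zero when $L\to\infty$ and then $T\to\infty$. The increment bound passes to the cylinder. So on the cylinder $\ell^{-2}M_{\lfloor\ell t\rfloor}$ converges to the ground state process of $\sH(s,\omega,g)$. Also, on the cylinder,
\[
0\le\la M_0M_j\ra\le e^{-m_1|j|}\la M_0^2\ra\le e^{-m_1|j|}\la M_0^2\ra_N\Tr\sT^N\le C\ell^4e^{-m_1|j|}.
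\]
With the Gaussian inequality and \eqref{eq:spec}, this gives convergence of moments and of $\ell^{-2}\chi_L=\ell^{-5}\sum_j\la M_0M_j\ra$.

Set $\lambda=\omega^{2/3}g^{-1/3}$ and $\tilde s=zs\lambda^2/\omega$. The substitution $x=(\lambda/\omega)^{1/2}y$ turns $\sH(s,\omega,g)$ into $\lambda^{-1}\sH_{\tilde s}$. We have therefore shown that
\begin{equation}\label{eq:limits}
\lambda\ell m_j\to\mathsf m_j(\tilde s),\qquad
\ell^{-2}M_{\lfloor\lambda\ell t\rfloor}\Rightarrow(\lambda/\omega)^{1/2}\sX_{\tilde s}(t),\qquad
\ell^{-2}\chi_L\to\frac{\lambda^2}\omega f(\tilde s).
\end{equation}

\smallskip\noindent\emph{Step 3: admissibility.} Fix $s_0\ge1$. Choose $\Lambda$ larger than the last limit in \eqref{eq:limits} for all $|s|\le s_0$. Let $s_L$ be the largest $s\le s_0$ for which $\chi_L\le\Lambda\ell^2$. Then $s_L\ge-1$ for large $L$, and $s_L$ is admissible. If $s_L<s_0$ infinitely often, then by continuity $\chi_L=\Lambda\ell^2$ at those values, which contradicts \eqref{eq:limits}. So every bounded sequence is admissible along our subsequence.

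\smallskip\noindent\emph{Step 4: conclusion.} Taking $s=0$ in \eqref{eq:limits} gives
\[
\lambda_L\sim\lambda\ell,\qquad zw_L\sim\frac{\omega}{\lambda^2\ell^2},\qquad h_LA\sim(\lambda/\omega)^{1/2}\ell^2 .
\]
Since $(\omega,g)$ lies in a fixed compact set and the original sequence was arbitrary, this proves Theorem~\ref{thm:1}. With these asymptotic formulas, \eqref{eq:limits} is Theorem~\ref{thm:2} with $\tilde s$ in place of $s$. Its limits do not depend on the subsequence, so the proof is complete.
\end{proof}

\section{The energy observable: proof of Proposition~\ref{prop:energy}}\label{sec:energy}

We first replace two adjacent spins by two spins at a large fixed distance, at the cost of a constant factor. We then spread the two spins over an entire layer, at no further cost.

\subsection{Random currents}\label{sec:currents}

A current $\bn$ on a finite graph assigns a nonnegative integer to each edge and has weight $\prod_e\beta^{\bn_e}/\bn_e!$. Its \emph{sources} are the vertices of odd total degree. If $Z^B$ is the total weight of currents with source set $B$, and $Z=Z^\varnothing$, then $\la\prod_{x\in B}\sigma_x\ra=Z^B/Z$. A pair $pq$ stands for the source set $\{p\}\triangle\{q\}$. Under $\P^{B,B'}$ we sample two independent currents with sources $B$ and $B'$. Connections and clusters $\cC(\cdot)$ refer to their sum. A subscript $\setminus S$ means that the vertices of $S$ are deleted.

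The \emph{switching lemma} \cite{Aize82} states that, given the sum, exchanging one unit of current between the two currents on each edge of a path from $p$ to $q$ is a weight-preserving bijection. It changes both source sets by $pq$. Consequently,
\begin{equation}\label{eq:r}
\P^{pq,\varnothing}(w\in\cC(p))=r_{pq}(w):=\frac{G(p,w)G(w,q)}{G(p,q)},
\end{equation}
and, conditionally on this event, the sum has the same law as under $\P^{pw,wq}$. Also, with $\pp(a,b;x,y)=\P^{ax,by}(a\not\leftrightarrow b)$,
\begin{equation}\label{eq:u4}
u_4(a,b,x,y)=-2G(a,x)G(b,y)\,[1-\pp(a,b;x,y)].
\end{equation}

A current with sources $pq$ has a \emph{backbone} $\gamma$. This is a path from $p$ to $q$ along edges of odd current, found by a deterministic exploration which examines a set $\bar\gamma$ of edges incident to $\gamma$. Its weight is $G(p,q)$ times its probability. We use the following standard facts \cite{Aize82,AF86}.
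\begin{enumerate}
\item[(B1)] Given $\gamma$ and the current on $\bar\gamma$, the remainder is a sourceless current on the other edges.
\item[(B2)] The backbones that visit $v$ and then $w$ have total weight at most $G(p,v)G(v,w)G(w,q)$.
\item[(B3)] The backbones that avoid $w$ have total weight at most $G_{\setminus w}(p,q)$.
\end{enumerate}

Let $\Theta_S(pq)=G_{\setminus S}(p,q)/G(p,q)\in[0,1]$, which is zero if $p$ or $q$ is in $S$. Set $\Theta_S(\varnothing)=1$. Let each of $P_1,P_2$ be a pair or empty, and let $S$ be the union of the clusters of their endpoints. Define $S'$ in the same way from $P_1',P_2'$.

Take two currents with sources $P_1\triangle P'_1$ and $P_2\triangle P_2'$. For disjoint sets $S,S'$, the weight of the event that the two unions are these sets has the form
\begin{equation}\label{eq:WW}
W(S)\,W'(S')\,Z_{\setminus(S\cup S')}^2 .
\end{equation}
Here $W(S)$ involves only the edges inside $S$ and the sources $P_1,P_2$, and similarly for $W'(S')$. Summing \eqref{eq:WW} in either order gives, for any function $\psi$ of $S'$,
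\begin{equation}\label{eq:exch}
\E^{P_1,P_2}\big[\Theta_S(P_1')\Theta_S(P'_2)\,\E_{\setminus S}^{P_1',P_2'}\psi\big]
=\E^{P_1',P_2'}\big[\psi\,\Theta_{S'}(P_1)\Theta_{S'}(P_2)\big].
\end{equation}
The same decomposition gives
\begin{equation}\label{eq:nested}
\pp(a,b;x,y)=\E^{ax,\varnothing}\,\Theta_{\cC(a)}(by).
\end{equation}
By the Griffiths inequalities, $Z/Z_{\setminus S}$ increases when edges are added to the graph. In particular,
\begin{equation}\label{eq:super}
Z_{\setminus(S\cup S')}\,Z\ge Z_{\setminus S}\,Z_{\setminus S'}.
\end{equation}

\begin{lemma}\label{lem:currents}
(i) For any sets $S,S'$,
\[
0\le\Theta_S(pq)-\Theta_{S\cup S'}(pq)\le\sum_{w\in S'}r_{pq}(w).
\]
(ii) Let $S$ be as in \eqref{eq:exch}, and let $\nu$ be a probability measure on the vertices. Then
\[
\E^{P_1,P_2}\Big|\Theta_S(bp)-\sum_u\nu(u)\Theta_S(bu)\Theta_S(up)\Big|
\le\Big(2\sum_{u,v}\nu(u)\nu(v)\frac{G(u,v)G(b,p)}{G(b,v)G(u,p)}-1\Big)^{1/2}.
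\]
\end{lemma}

\begin{proof}
(i) Apply \eqref{eq:exch} with the degenerate pair $ww$, for which $\Theta_S(ww)=\mathbf 1_{w\notin S}$. This gives
\begin{equation}\label{eq:one}
1-r_{pq}(w)=\E^{\varnothing,\varnothing}\Theta_{\cC(w)}(pq)\le\Theta_{\{w\}}(pq).
\end{equation}
Thus, in any subgraph, deleting $w$ lowers the two-point function of $p,q$ by at most $G(p,w)G(w,q)$. Now delete the vertices of $S'$ one at a time.

(ii) By \eqref{eq:exch} and \eqref{eq:one},
\[
\P^{bu,up}(v\leftrightarrow u)=\E^{\varnothing,\varnothing}\big[1-\Theta_{\cC(v)}(bu)\Theta_{\cC(v)}(up)\big]\le r_{bu}(v)+r_{up}(v).
\]
With \eqref{eq:r}, this gives the bound from \cite{ADC}:
\[
\P^{bp,\varnothing}(u,v\in\cC(b))\le\frac{G(b,u)G(u,v)G(v,p)+G(b,v)G(v,u)G(u,p)}{G(b,p)} .
\]
Let $\mathcal N=\sum_u\nu(u)\mathbf 1_{u\in\cC(b)}/r_{bp}(u)$. Under $\P^{bp,\varnothing}$ it has mean $1$, and its standard deviation is at most the right-hand side of (ii). By \eqref{eq:r} on the graph with $S$ deleted,
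\[
\Theta_S(bp)\,\E^{bp,\varnothing}_{\setminus S}\mathcal N=\sum_u\nu(u)\Theta_S(bu)\Theta_S(up).
\]
So, by \eqref{eq:exch} with $\psi=|\mathcal N-1|$, the left-hand side of (ii) is at most $\E^{bp,\varnothing}|\mathcal N-1|$.
\end{proof}

Part (i), with \eqref{eq:r}, \eqref{eq:u4} and \eqref{eq:nested}, recovers Aizenman's tree bound
\begin{equation}\label{eq:tree}
|u_4(x_1,x_2,x_3,x_4)|\le2\sum_w\prod_{i=1}^4G(x_i,w).
\end{equation}

\subsection{Separating two adjacent spins}

Consider a sequence of tori whose sides tend to infinity, with $\beta\to\beta_c$ and $\|G-G_c\|_3\to0$. Here a torus is identified with a centred box. Our tori qualify along admissible sequences, by Proposition~\ref{prop:apriori}(i) and because $V\ell^{-6}\to0$. We call a sequence of points $p$ \emph{regular} if
\begin{equation}\label{eq:reg}
\sum_wG(w)^3\Big|\frac{G(w,p)}{G(p)}-1\Big|\to0 .
\end{equation}

\begin{lemma}\label{lem:sep}
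There is a $z_0\ge0$, depending only on $d$, with the following property. For each $\delta>0$ and each neighbour $b$ of $a=0$, there is a finitely supported measure $\eta$ on pairs $(v,u)\in\Z^d\times\Z^d$ whose total mass is within $\delta$ of $z_0/2d$, with $\eta(|u-v|\le1/\delta)\le\delta$, such that for all sequences as above and all regular $x,y$,
\[
\limsup\frac{\big|U(a,b;x,y)-\int U(v,u;x,y)\,d\eta\big|}{G(x)G(y)}\le\delta .
\]
\end{lemma}

\begin{proof}
We first construct finitely supported probability measures $\nu$ on $\Z^d$, with $\max_u\nu(u)$ as small as we like, such that
\begin{equation}\label{eq:nu}
\sum_u\nu(u)\frac{G_c(u-w)}{G_c(u)}\le1\quad(w\in\Z^d),\qquad
2\sum_{u,v}\nu(u)\nu(v)\frac{G_c(u-v)}{G_c(v)}\le1+\delta^2 .
\end{equation}
Let $\alpha_R(u)=\prod_i\max\{1-|u_i|/R,0\}$ for $R\in\mathbb N$. The function $\alpha_R*G_c$ is positive definite and tends to zero at infinity. Its maximum is $a_R=(\alpha_R*G_c)(0)$, and $a_R\to\infty$ since $\chi^\Z(\beta_c)=\infty$. Let $\nu_R=\alpha_RG_c/a_R$, and let $\nu$ be the average of $\nu_{R_1},\ldots,\nu_{R_k}$.

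The first inequality in \eqref{eq:nu} then holds. The left-hand side of the second is
\[
\frac2{k^2}\sum_{i,j}\sum_u\nu_{R_i}(u)\frac{(\alpha_{R_j}*G_c)(u)}{a_{R_j}} .
\]
Each sum over $u$ is at most $1$, and those with $i>j$ are arbitrarily small if $R_1<\cdots<R_k$ increase fast enough. For large $k$ this gives \eqref{eq:nu}.

Take two such measures $\nu,\nu'$. Choose $u_0-b$ according to $\nu$, and then $u-u_0$ and $v-a$ independently according to $\nu'$. We write $\mathsf A$ for the average over these choices. We write $\approx$ when the limit superior of the absolute difference is at most $C\delta$.

For fixed points $p,q,a'$, the Griffiths inequalities give $r_{pq}(w)\le C'G(w)^2$ and $G(a',w)\le C'G(w)$. So, for regular $x$,
\begin{equation}\label{eq:lim}
\sum_wr_{pq}(w)\,r_{a'x}(w)\to\sum_wr^c_{pq}(w)\,G_c(w-a'),
\end{equation}
where $r^c$ is defined using $G_c$. Note that $r^c_{pq}$ is summable and that $G_c*G_c$ tends to zero at infinity, because $d>4$. By \eqref{eq:nu}, for a translate of $\nu$ or $\nu'$ and a regular endpoint, the error in Lemma~\ref{lem:currents}(ii) is at most $\delta+o(1)$.

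Let $\cC=\cC(a)$. We start from \eqref{eq:nested} and apply Lemma~\ref{lem:currents}(ii) twice:
\[
\pp(a,b;x,y)\approx\mathsf A\,\E^{ax,\varnothing}\big[\Theta_\cC(bu_0)\,\Theta_\cC(u_0u)\,\Theta_\cC(uy)\big].
\]
We drop the middle factor. By Lemma~\ref{lem:currents}(i), \eqref{eq:lim} and \eqref{eq:nu}, the limiting error is at most $\mathsf A(G_c*G_c)(u_0-a)$. This is at most $\delta$ once $\max\nu$ is small. Next we use \eqref{eq:exch}, and then Lemma~\ref{lem:currents}(ii) once more. With $S=\cC(b)$ and $S'=\cC(u)$, this gives
\[
\pp(a,b;x,y)\approx\mathsf A\,\E^{bu_0,uy}\big[\Theta_{S\cup S'}(ax)\big]
\approx\mathsf A\,\E^{bu_0,uy}\big[\Theta_{S\cup S'}(av)\,\Theta_{S\cup S'}(vx)\big].
\]

By \eqref{eq:WW} and \eqref{eq:super}, the law of $(S,S')$ dominates, on disjoint pairs of sets, the product of the laws of $S$ under $\P^{bu_0,\varnothing}$ and of $S'$ under $\P^{uy,\varnothing}$. We may therefore use the product law, with error at most $\sum_wr_{bu_0}(w)r_{uy}(w)$. By Lemma~\ref{lem:currents}(i), we may then replace the two factors by $\Theta_S(av)$ and $\Theta_{S'}(vx)$. By \eqref{eq:lim} and \eqref{eq:nu}, these three replacements have total limiting error at most
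\[
\mathsf A\Big[\sum_wr^c_{bu_0}(w)G_c(w-u)+(G_c*G_c)(u-a)+\sum_wr^c_{bu_0}(w)G_c(w-v)\Big].
\]
With $\nu$ fixed, this is at most $\delta$ once $\max\nu'$ is small. By \eqref{eq:nested}, we conclude that
\[
\pp(a,b;x,y)\approx\mathsf A\big[\pp(a,b;v,u_0)\,\pp(v,u;x,y)\big].
\]

The first factor on the right converges to its value $\pp_c(a,b;v,u_0)\in[0,1]$ on $\Z^d$ at $\beta_c$, since \eqref{eq:u4} expresses it through local correlations. Define $\eta$ by $\int\psi\,d\eta=\mathsf A[\pp_c(a,b;v,u_0)\psi(v,u)]$. If $\max\nu'$ is small then $\eta(|u-v|\le1/\delta)\le\delta$. For fixed $v,u$ and regular $x,y$, \eqref{eq:u4} gives
\[
U(v,u;x,y)=2G(x)G(y)\,[\pp(v,u;x,y)+o(1)].
\]
This proves the estimate with $C\delta$ in place of $\delta$. The mass of $\eta$ is at most $1$, and by symmetry it does not depend on $b$. Finally, choose $\delta_k\to0$ along which the masses converge, and call the limit $z_0/2d$.
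\end{proof}

Most points are regular. Indeed, by monotonicity of $G$ in each coordinate, with $\mathbf e_i$ the unit vectors,
\[
\sum_p|G(p+\mathbf e_i)-G(p)|\le2\sum_{p:p_i=0}G(p).
\]
On $\T_N$ the right-hand side is $O(\ell+\ell^2/L)=o(\ell^2)$, by Proposition~\ref{prop:apriori}(i). Multiply the sum in \eqref{eq:reg} by $G(p)$ and sum over $p$. By dominated convergence, the result is $o(\ell^2)$. So, by Markov's inequality, there is a set $\mathcal R$ on which \eqref{eq:reg} holds uniformly, with
\begin{equation}\label{eq:bad}
\sum_{p\notin\mathcal R}G(p)=o(\ell^2).
\end{equation}
The estimate of Lemma~\ref{lem:sep} is then uniform in $x,y\in\mathcal R$.

For $k\in\R$, let $\hat G^\Z_\beta(k)=\sum_xG^\Z_\beta(x)e^{ikx_1}$.

\begin{corollary}\label{cor:Zd}
As $\beta\uparrow\beta_c$, uniformly in $k$,
\[
\partial_\beta\hat G^\Z_\beta(k)=z_0\hat G^\Z_\beta(k)^2+o(\chi^\Z(\beta)^2).
\]
In particular, $z$ exists and $z=z_0>0$.
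\end{corollary}

\begin{proof}
Lemma~\ref{lem:sep} applies to $\Z^d$ with $\beta\uparrow\beta_c$, since for each $\beta$ we may replace $\Z^d$ by an arbitrarily large torus (see \eqref{eq:Zd} and Lemma~\ref{lem:cover}). Write $\chi=\chi^\Z(\beta)$. By \eqref{eq:Zd}, hyperplane sums of $G$ are $O(\sqrt\chi)$, so \eqref{eq:bad} holds with $o(\chi)$ on the right-hand side. For fixed $v,u$, the tree bound \eqref{eq:tree} gives
\[
\sum_{x,y}|U(v,u;x,y)-2G(x)G(y)|\le2\chi^2(G_c*G_c)(u-v)+o(\chi^2).
\]
We apply Lemma~\ref{lem:sep} for $x,y\in\mathcal R$ and \eqref{eq:Leb} for the other pairs, and let $\delta\to0$. This gives
\[
\sum_{x,y}\Big|U(0,b;x,y)-\frac{z_0}dG(x)G(y)\Big|=o(\chi^2).
\]
The first claim follows, because $\partial_\beta\hat G^\Z_\beta(k)=\sum_{i=1}^d\sum_{x,y}e^{ik(y_1-x_1)}U(0,\mathbf e_i;x,y)$. At $k=0$ it says that $\partial_\beta\chi^{-1}\to-z_0$. The second claim then follows from \eqref{eq:Zd}.
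\end{proof}

\subsection{Spreading over a layer}

Let $\theta$ be a reflection of $\T_N$ in a coordinate $i\ge2$ whose fixed set, the \emph{mirror}, consists of two hyperplanes of sites. Deleting the mirror leaves two components $\Hh$ and $\theta\Hh$.

\begin{lemma}\label{lem:fold}
Along an admissible sequence, uniformly in distinct $v,u\in\Hh$ with $|v_1|,|u_1|\le N/16$, and in $x,y$ with $|x_1|,|y_1|\ge N/5$,
\[
|U(v,u;x,y)-U(v,\theta u;x,y)|\le\ell^{-4}\big[\epsilon(|u-v|)+o(1)\big],
\]
where $\epsilon(R)\downarrow0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Fold a single current by adding $\bn_{\theta e}$ to $\bn_e$, for each edge $e$ that meets $\Hh$. Let $S$ be the cluster of $u$ in the folded current. If $S$ reaches the mirror, then switching along a path from $u$ to the mirror exchanges the sources $u$ and $\theta u$. So for any source set $B$, in the difference $\la\sigma_B\sigma_u\ra-\la\sigma_B\sigma_{\theta u}\ra$ only configurations with $S\subset\Hh$ remain.

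In these configurations $S$ and $\theta S$ are isolated, and each contains an even number of sources. The weight factorises into that of a pair of currents inside $S$ and that of a current outside $S\cup\theta S$. The monotonicity behind \eqref{eq:super} gives
\begin{equation}\label{eq:foldZ}
Z_{\setminus(S\cup\theta S)}/Z\le(Z_{\Hh\setminus S}/Z_\Hh)^2 .
\end{equation}
Thus weights of events concerning $S$ are bounded by the corresponding weights for two independent currents on $\Hh$.

With $B=\{v\}$, we obtain $G(v,u)-G(v,\theta u)=\sum_S\mathsf w(S)$. Here $\mathsf w(S)$ is the normalised weight of $S$ when the sources are $v,u\in S$. By \eqref{eq:foldZ} and \eqref{eq:r},
\[
\sum_{S\ni w}\mathsf w(S)\le G_\Hh(v,w)G_\Hh(w,u).
\]

Now include the sources $x,y$. Suppose first that $S$ contains $x^*\in\{x,y,\theta x,\theta y\}$, and let $B_1$ be the source set of one of the two currents inside $S$. By \eqref{eq:foldZ} and the switching lemma, the total weight of such configurations is at most each of $\la\sigma_{B_1}\ra_\Hh$ and $\la\sigma_{B_1}\sigma_u\sigma_{x^*}\ra_\Hh$. One of these has an odd number of spins in the region $|x_1|\le N/16$. By the Gaussian inequality and Proposition~\ref{prop:apriori}(iii), it is $O(L^2e^{-cN/L})=o(\ell^{-4})$.

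The remaining configurations contribute $\sum_S\mathsf w(S)G_{\setminus(S\cup\theta S)}(x,y)$. By Lemma~\ref{lem:currents}(i), the quantity to be estimated is therefore at most
\[
\sum_{w\in\Hh}G_\Hh(v,w)G_\Hh(w,u)\big[G(x,w)G(w,y)+G(x,\theta w)G(\theta w,y)\big]+o(\ell^{-4}).
\]
Terms with $|w_1|>N/8$ are again negligible. For the others, the bracket is $O(\ell^{-4})$. Finally, by Proposition~\ref{prop:apriori}(i),
\[
G_\Hh(v,w)G_\Hh(w,u)\le C|w-v|_+^{2-d}|w-u|_+^{2-d}+C\ell^{-2}\big[G_\Hh(v,w)+G_\Hh(w,u)\big].
\]
The sum over $w$ of the first term tends to zero as $|u-v|\to\infty$, since $d>4$. The sum of the second is $O(L^2/\ell^2)=o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
Let $F=\ell^{-2}\sum_{N/4\le j\le3N/4}O_j$. We must show that $\la O_0;F\ra=o(\ell)$. The variance of $F$ is bounded, by \eqref{eq:var}. Also, $F=\sum_{x,y}c_{xy}\sigma_x\sigma_y$ with symmetric coefficients that obey $\sum_y|c_{xy}|\le C\ell^{-2}$, so that $\sum_{x,y}|c_{xy}|\le C\ell^2$. All points that occur have $|x_1|\ge N/4-1$, and for these $G(x)\le C\ell^{-2}$.

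Let $b$ be a neighbour of $0$. We use Lemma~\ref{lem:sep} for $x,y\in\mathcal R$, and \eqref{eq:Leb} and \eqref{eq:bad} for the other pairs. This gives
\[
\la\sigma_0\sigma_b;F\ra=\int\la\sigma_v\sigma_u;F\ra\,d\eta+(O(\delta)+o(1))\ell^{-2}.
\]
By \eqref{eq:Leb}, each $\la\sigma_v\sigma_u;F\ra$ is $O(\ell^{-2})$. So the pairs with $|u-v|\le1/\delta$ contribute $O(\delta\ell^{-2})$.

Fix one of the other pairs. A single reflection can move a coordinate $u_i-v_i$, $i\ge2$, to any value of the same parity and larger modulus. We apply Lemma~\ref{lem:fold} once in each of these directions. It allows us to replace $u$ by all but a vanishing fraction of the points in its layer that have the same parities, with error $C(\epsilon(1/\delta)+o(1))\ell^{-2}$. Let $\bar\sigma_u$ be the average of the spins at all such points. Since $F$ is invariant under translations within the layers,
\[
\la\sigma_v\sigma_u;F\ra=\la\bar\sigma_v\bar\sigma_u;F\ra+O(\epsilon(1/\delta)+o(1))\,\ell^{-2}.
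\]
For fixed $u$, \eqref{eq:GD} shows that $\bar\sigma_u-M_0/A$ has $L^4$ norm $O(A^{-1/2})=O(\ell^{-3/2})$, whereas $M_0/A$ has $L^4$ norm $O(\ell^{-1})$. So we may replace $\bar\sigma_v\bar\sigma_u$ by $(M_0/A)^2$, with error $O(\ell^{-5/2})$. Letting $\delta\to0$, and recalling that $z_0=z$, we find that
\[
\la\sigma_0\sigma_b;F\ra=\frac z{2d}\la(M_0/A)^2;F\ra+o(\ell^{-2}).
\]
The same holds for every edge in $E_0$, and with $M_1$ in place of $M_0$. These edges have total weight $dA$, so summation gives $\la O_0;F\ra=o(A\ell^{-2})=o(\ell)$.
\end{proof}

\section{The law of the zero mode: proof of Proposition~\ref{prop:circle}}\label{sec:zero}

\subsection{The Gaussian part}

\begin{lemma}\label{lem:kinetic}
Every sequence of values of $L$ has a subsequence along which, locally uniformly in $\tau>0$ and $p\in\R$,
\[
\ell^{-2}\hat G^\Z_{\beta_c-\tau\ell^{-2}}(p/\ell)\to\frac1{z\tau+\omega p^2},
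\]
for some $\omega\in[\beta_c,C]$ with $C=C(d)$.
\end{lemma}

\begin{proof}
By \eqref{eq:Zd} and Corollary~\ref{cor:Zd}, the functions on the left are locally bounded and equicontinuous. Any limit $\mathsf F$ obeys $\partial_\tau\mathsf F=-z\mathsf F^2$ and $\mathsf F(\tau,0)=1/(z\tau)$. The second and fourth moments of the bound \eqref{eq:Zd} give
\[
\mathsf F(\tau,p)=\frac1{z\tau}-a_\tau p^2+O(p^4\tau^{-3}),\qquad0\le a_\tau\le C\tau^{-2}.
\]
For fixed $p$ this is positive when $\tau$ is large. Hence $1/\mathsf F=z\tau+\psi(p)$ for some function $\psi$, and $\psi(p)=z^2\tau^2a_\tau p^2+O(p^4/\tau)$. Letting $\tau\to\infty$ shows that $\psi(p)=\omega p^2$ with $\omega\le C$. The infrared bound gives $\omega\ge\beta_c$.
\end{proof}

We pass to a further subsequence along which the law of $X$ at $s=-1$ converges for each $T=1,2,4,\ldots$. From now on $T$ is fixed, constants may depend on it, and $\mu$ denotes the limit. By Lemma~\ref{lem:tilt}, the law at $s=-K^2$ converges to
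\begin{equation}\label{eq:muK}
\mu_K\propto e^{-k^2Q/2}\mu,\qquad k^2=z(K^2-1).
\end{equation}
Moments and exponential moments converge too. So the sign conditions and correlation inequalities of Section~\ref{sec:known} pass to $\mu_K$.

\subsection{Cumulants at large mass}

Let $\cG_K$ be the covariance of $\mu_K$ and let $\kappa_n$ denote its cumulants. Let $M=\int X$ and $\phi_K(t)=Ke^{-cK|t|}$, and write $(\cdot,\cdot)$ for the inner product of $L^2(\R/T\Z)$.

\begin{lemma}\label{lem:cum}
For large $K$ the following hold.
\begin{enumerate}
\item[(i)] $0\le\cG_K(t)\le CK^{-2}\phi_K(t)$, and $\|\cG_K-(zK^2-\omega\partial_t^2)^{-1}\|\le CK^{-5}$ in operator norm.
\item[(ii)] $0\le-\kappa_4(X(t_1),\ldots,X(t_4))\le CK^{-8}\int\prod_i\phi_K(t-t_i)\,dt$.
\item[(iii)] For an unbounded set of values of $K$, $-\kappa_4(M)\ge cK^{-8}$.
\item[(iv)] As $K\to\infty$, uniformly in real functions $h$ with $\|h\|_\infty\le K^{2.07}$,
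\[
\log\mu_K(e^{(h,X)})=\tfrac12(h,\cG_Kh)+\tfrac1{24}\kappa_4((h,X))+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i), (ii). On $\T_N$ we have $\la X(0)X(jT/N)\ra=\ell^{-1}\sum_{x:x_1=j}G(x)$. The Fourier transform of $\Gamma$ is that of $G^\Z_\beta$. So (i) follows from Proposition~\ref{prop:apriori}(ii) and Lemma~\ref{lem:kinetic}. Part (ii) follows from (i), by summing \eqref{eq:tree} over four layers.

\smallskip\noindent(iii). By (i), $\ell^{-2}\chi\to(zK^2)^{-1}+O(K^{-5})$ on $\T_N$ at $s=-K^2$. By the mean value theorem, there is an $s_L\in[-4K^2,-K^2]$ at which $\partial_\beta\chi\ge c\chi^2$. We work at that point.

Choose $(p,q)$ with probability $G(p,q)/V\chi$, and let $\gamma$ be the backbone of a current with sources $pq$. Deleting an edge $wb$ lowers $G(p,q)$ by at least $\tanh\beta\cdot U(w,b;p,q)$. So, by (B3) and (B2),
\[
\P(w\in\gamma)\ge\frac{c\,\partial_\beta\chi}{V\chi}\ge\frac{c\chi}V,\qquad\P(w,w'\in\gamma)\le\frac{2\chi G(w,w')}V .
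\]
The number of common vertices of two independent copies of $\gamma$ therefore has mean at least $c\chi^2/V$ and second moment at most $4\chi^2\|G\|_2^2/V$. The two copies thus meet with probability at least $c\chi^2/V$. By \eqref{eq:u4}, the sum of $-u_4$ over its four arguments is at least $cV\chi^4$.

We multiply by $\ell^{-12}$ and pass to a subsequence with $s_L\to-K'^2$, where $K'\in[K,2K]$. By Lemma~\ref{lem:tilt}, this gives (iii) for $\mu_{K'}$.

\smallskip\noindent(iv). We first show that
\begin{equation}\label{eq:k6}
\kappa_6(M)\le CK^{-25/2}\log^3K .
\end{equation}
Divide the circle into $\lceil K\rceil$ equal arcs, let $Y_i$ be the integral of $X$ over arc $i$, and expand $\kappa_6(M)$ in joint cumulants of the $Y_i$. All terms are nonnegative. Let $r=\lceil\log^2K\rceil$. By \eqref{eq:LY}, the sum of $r$ consecutive $Y_i$ obeys $\kappa_6\le C|\kappa_4|^{3/2}$, and by (ii) this is at most $C(rK^{-9})^{3/2}$. So the terms whose arcs lie among $r$ consecutive ones contribute at most $CK(rK^{-9})^{3/2}$.

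In each other term, the arcs split into two nonempty groups separated by at least $r/7$ arcs. The cumulant would vanish if the groups were independent. The $Y_i$ are sub-Gaussian with variance $O(K^{-3})$, so truncating them at $\pm1$ causes an error $O(e^{-cK^3})$. They are associated, by the FKG inequality. Newman's inequality \cite{New80} for associated variables states that
\[
|\operatorname{Cov}(F(Y),F'(Y))|\le\sum_{i,j}\operatorname{Lip}_i(F)\operatorname{Lip}_j(F')\operatorname{Cov}(Y_i,Y_j).
\]
Applied to the truncated monomials in the two groups, together with (i), it bounds the cumulant by $Ce^{-cr}$. There are $O(K^6)$ terms, so \eqref{eq:k6} follows.

The cumulants of each order have a fixed sign. Hence, by \eqref{eq:LY}, for $n\ge3$,
\[
\frac{|\kappa_{2n}((h,X))|}{(2n)!}\le\|h\|_\infty^{2n}\frac{|\kappa_{2n}(M)|}{(2n)!}\le\big(\|h\|_\infty^6\,\kappa_6(M)\big)^{n/3}.
\]
Since $6\cdot2.07<25/2$, the cumulant series converges and its terms of order six and higher sum to $o(1)$.
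\end{proof}

\subsection{Identification of the limit}\label{sec:ident}

\begin{proof}[Proof of Proposition~\ref{prop:circle}]
Let $\mu'$ be the centred Gaussian law with covariance $(z-\omega\partial_t^2)^{-1}$. Its analogue $\mu_K'$ of \eqref{eq:muK} has covariance $(zK^2-\omega\partial_t^2)^{-1}$. We let $K\to\infty$ through values as in Lemma~\ref{lem:cum}(iii), chosen so that $-k^8\kappa_4(M)/6T$ converges. By Lemma~\ref{lem:cum}(ii)--(iii), the limit $g_T$ lies in an interval $[c,C]$ that depends only on $d$ and $T$.

Let $P$ be the orthogonal projection onto the functions that are constant on each of $\lceil K^{2.1}\rceil$ equal arcs. Sample $X$ from the law proportional to $e^{-k^2\|X-PX\|_2^2/2}\mu$. The increment bound gives $k^2\mu(\|X-PX\|_2^2)\to0$, so this law tends to $\mu$ in total variation. Let $\zeta$ be an independent standard Gaussian vector in the range of $P$, and set
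\[
Y=PX+k^{-1}\zeta .
\]
Since $\|Y-PX\|_2^2+\|X-PX\|_2^2=\|Y-X\|_2^2$, the density of $Y$ is proportional to
\[
e^{-k^2\|Y\|_2^2/2}\,\mu_K\big(e^{k^2(Y,X)}\big).
\]
We make the same construction with $\mu'$, and compare the two densities of $Y$.

In both constructions $\|Y\|_\infty\le K^{0.06}$ with probability tending to $1$, because $\|\zeta\|_\infty/k$ is of order $K^{0.05}\sqrt{\log K}$. On this event, Lemma~\ref{lem:cum}(iv) applies with $h=k^2Y$. By Lemma~\ref{lem:cum}(i), the two quadratic terms differ by $O(K^{4-5+0.12})=o(1)$. The ratio of the densities is therefore
\begin{equation}\label{eq:ratio}
c_K\exp\Big(-\frac{g_T+o(1)}4\int\Psi_K(t_1,\ldots,t_4)\prod_{i=1}^4Y(t_i)\,dt_i+o(1)\Big).
\end{equation}
Here $c_K$ is a constant, and $\Psi_K=T\kappa_4(X(t_1),\ldots,X(t_4))/\kappa_4(M)$. The kernel $\Psi_K$ is nonnegative and translation invariant, its integral is $T$, and it is at most $C\int\prod_i\phi_K(t-t_i)\,dt$.

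In both constructions, the integral in \eqref{eq:ratio} differs from $\int X^4$ by a term that tends to zero in probability. To see this, expand $Y=PX+k^{-1}\zeta$. The term without $\zeta$ is handled by continuity of $X$. For a term with $j\ge1$ factors of $\zeta$, we compute the second moment given $X$ by Wick's theorem. The covariance of $\zeta$ is nonnegative, so we may replace $PX$ by $\|X\|_\infty$ and $\Psi_K$ by its upper bound. Since $k^{-1}(\phi_K*\zeta)(t)$ is Gaussian with variance $O(K/k^2)$, the second moment is $O(\|X\|_\infty^{8-2j}K^{-j})$.

Similarly, $\bar Y=\phi_K*Y/\|\phi_K\|_1$ obeys $\|\bar Y-X\|_4\to0$ in probability. So there is a set of values of $Y$, with probability tending to $1$ in both constructions, on which \eqref{eq:ratio} equals $c_K\exp(-\frac14g_T\int\bar Y^4+o(1))$. For bounded continuous $F$ on $L^4(\R/T\Z)$, we integrate $F(\bar Y)$ over this set and obtain
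\[
\mu(F)+o(1)=c_K\Big[\mu'\big(Fe^{-\frac14g_T\int X^4}\big)+o(1)\Big].
\]
The choice $F=1$ determines the limit of $c_K$. It follows that $\mu=\mu^T_{-1,\omega,g_T}$.
\end{proof}

\appendix
\section{Covering estimates: proof of Proposition~\ref{prop:apriori}}\label{app}

The next lemma is due to Liu, Panis and Slade \cite{LPS} in the case where $\Z^d$ covers a torus with equal sides. We need other coverings, so we include their argument.

\begin{lemma}\label{lem:cover}
Let $\pr:\tilde{\mathcal B}\to\mathcal B$ be a covering map of connected graphs, with $\mathcal B$ finite. Then
\begin{equation}\label{eq:cover}
G_{\mathcal B}(\pr o,x)\le\sum_{x':\,\pr x'=x}G_{\tilde{\mathcal B}}(o,x').
\end{equation}
For $\Z^d$ covering a torus, and $\beta_c/2\le\beta<\beta_c$,
\begin{equation}\label{eq:cover2}
\|\Gamma-G\|_1\le C\chi^\Z(\beta)^2\,\|\Gamma\|_2^2\,\|\Gamma-G^\Z_\beta\|_\infty ,
\end{equation}
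where the norms are taken over the torus, identified with a centred box.
\end{lemma}

\begin{proof}
Take a current $\bn$ on $\mathcal B$ and a current $\tilde\bn$ on a large finite subgraph $\Lambda\subset\tilde{\mathcal B}$. We explore from $o$, which is initially the only \emph{reached} vertex. At each step, take the first edge $\tilde e$ which is incident to a reached vertex and whose projection $e$ is unmatched, and match $\tilde e$ with $e$. If $\tilde\bn_{\tilde e}+\bn_e>0$, call $\tilde e$ \emph{open} and declare both its endpoints reached. The outcome depends only on these sums, so we may switch between $\bn$ and $\tilde\bn$ along any open path.

If $\bn$ has sources $\pr o$ and $x$, then some lift of $x$ is reached. Let $x^*$ be the first one. Switching along a path from $o$ to $x^*$ gives
\[
G_{\mathcal B}(\pr o,x)=\sum_{\pr x'=x}G_\Lambda(o,x')\,\P(x^*=x'),
\]
where now $\bn$ is sourceless and $\tilde\bn$ has sources $ox'$. This proves \eqref{eq:cover}.

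For \eqref{eq:cover2}, let $\gamma$ be the backbone of $\tilde\bn$. If $x^*=x'$ fails, then there are a vertex $y\in\gamma$ and a reached vertex $y'\ne y$ with $\pr y'=\pr y$. This is clear if $x'$ is reached. If it is not, consider an edge of $\gamma$ from a reached vertex to an unreached one. Its projection must have been matched with a different lift, and a reached endpoint of that lift serves as $y'$.

Follow an open path from $o$ to $y'$, and let $v$ be its last vertex within distance $1$ of $\gamma$. The rest of the path avoids $\bar\gamma$. By (B1), switching along it shows that, given $\gamma$, this has probability at most $G^\Z_\beta(y'-v)\Gamma(y'-v)$. At the cost of a constant, we may take $v$ to lie on $\gamma$. We sum over $y'$, and then over $\gamma$ using (B2), to obtain
\[
\|\Gamma-G\|_1\le C\chi^\Z(\beta)^2\sum_{w\in\Z^d}G^\Z_\beta(w)\,\Gamma(w)\,[\Gamma(w)-G^\Z_\beta(w)].
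\]
Grouping the points $w$ by their projection, we see that the last sum is at most the sum over the torus of $\Gamma[\Gamma^2-(G^\Z_\beta)^2]$. This is at most $2\|\Gamma\|_2^2\|\Gamma-G^\Z_\beta\|_\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
(ii). Let $\eps=\beta_c-\beta\ge\ell^{-2}$. We sum \eqref{eq:Zd} over the nontrivial periodic images of $x$, and compare the sum over the transverse directions with an integral over $\R^{d-1}$. This gives
\begin{equation}\label{eq:per}
0\le\Gamma(x)-G^\Z_\beta(x)\le\frac C{A\sqrt\eps}e^{-c\sqrt\eps|x_1|}\qquad(x\in\T_N).
\end{equation}
The images with no transverse shift contribute at most $CN^{2-d}e^{-c\sqrt\eps N}$, which obeys the same bound because $N\ge L$. With $\eps=K^2\ell^{-2}$, the bounds on $\|G\|_2$, on the layer sums and on $\|G-\Gamma\|_1$ now follow from Lemma~\ref{lem:cover}. Letting $N\to\infty$ in \eqref{eq:cover} gives $\chi_L\le\chi^\Z\le C/\eps$.

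The quantity $\Phi_L=2\log\Tr\sT^N-\log\Tr\sT^{2N}$ is nonnegative, and it vanishes at $\beta=0$. By \eqref{eq:cover} for the double cover of $\T_N$ by $\T_{2N}$,
\begin{equation}\label{eq:dPhi}
\partial_\beta\Phi_L\le2dV\max_{|b|=1}G_{\T_{2N}}(N\mathbf e_1+b).
\end{equation}
By \eqref{eq:Zd} and \eqref{eq:per}, the right-hand side is at most $CN\eps^{-1/2}e^{-c\sqrt\eps N}$. Integration over $\eps\ge K^2\ell^{-2}$ gives $\Phi_L\le Ce^{-cK}$.

\smallskip\noindent(i). The cylinder covers $\T_N$, so $\chi\le\chi_L\le C\ell^2$. By Parseval's identity and the infrared bound,
\[
\|G\|_2^2\le\frac1V\Big(\chi^2+C\sum_{k\ne0}|k|^{-4}\Big)\le C\Big(\frac{\ell^4}V+\frac{N^4}V+1\Big)\le C .
\]
The pointwise bound on $G$ holds for $s\le-1$, by \eqref{eq:per} and monotonicity in $\beta$. It extends to $s>-1$, because \eqref{eq:Leb} gives $\partial_\beta G(x)\le2d\|G\|_2^2$. For $s>-1$, the right-hand side of \eqref{eq:dPhi} is then $O(\ell^2)$. Hence $\log\Tr\sT^N\le\Phi_L\le C$.

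\smallskip\noindent(iii). Let $R$ be a large constant, let $\beta_0=\beta_c-(RL)^{-2}$, and let $a=c/(2RL)$ with $c$ as in \eqref{eq:Zd}. Set
\[
\chi_a(\beta)=\max_v\sum_wG_\Hh(v,w)e^{a|w_1-v_1|}.
\]
The graph $\Hh$ is covered by a slab of $\Z^d$ whose width is less than $L$. So \eqref{eq:cover} and \eqref{eq:Zd} give $\chi_a(\beta_0)\le CRL^2$, with $C$ independent of $R$. By \eqref{eq:Leb}, the right derivative of $\chi_a$ is at most $2de^a\chi_a^2$. For bounded $s$, we conclude that
\[
\frac1{\chi_a(\beta)}\ge\frac1{CRL^2}-2de^a\Big(\frac1{R^2L^2}+\frac{|s|}{\ell^2}\Big)\ge\frac1{2CRL^2},
\]
once $R$ and then $L$ are large.
\end{proof}

\end{document}
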